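\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{penner}{Penner's Construction}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}\ }

\title{Pseudo-Anosov mapping classes with a power arising from Penner's construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the converse of a theorem of Shin and Strenner. A real number is the
stretch factor of a pseudo-Anosov mapping class with a power arising from
Penner's construction if and only if it is a bi-Perron unit with no Galois
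conjugate on the unit circle. Each such number is also the stretch factor of a
mapping class with no such power, which answers a question of theirs. Finally,
we give an algorithm that decides whether a pseudo-Anosov mapping class has a
power arising from Penner's construction.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S=S_{g,n}$ is a connected oriented surface of genus $g$ with $n$
punctures, and mapping classes preserve orientation. A pseudo-Anosov class
$f\in\Mod(S)$ has a representative that stretches one measured foliation by a
factor $\lambda>1$ and contracts a transverse one by the same factor
\cite{FLP}. Fried \cite{Fri85} showed that this \emph{stretch factor} is a
\emph{bi-Perron unit}. By this we mean an algebraic unit $\lambda>1$ whose
Galois conjugates other than $\lambda$ and $\lambda^{-1}$ lie in the open
annulus $\lambda^{-1}<|z|<\lambda$. (For the strict inequalities, apply
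\cite[Theorem~5.3]{McM03} to the orientation cover of the foliations.)

One of the main sources of pseudo-Anosov classes is the following theorem
\cite{Pen88}.

\begin{penner}
Let $A$ and $B$ be multicurves in minimal position that cut $S$ into disks and
once-punctured disks. Write $\tau_c$ for the Dehn twist $T_c$ if $c\in A$, and
for $T_c^{-1}$ if $c\in B$. Then every product of the $\tau_c$ that involves
all curves of $A\cup B$ is pseudo-Anosov.
\end{penner}

We call these classes \emph{Penner products}, and we call $f$ a \emph{Penner
root} if $f^k$ is a Penner product for some $k\ge1$. Penner asked whether all
pseudo-Anosov classes are Penner roots. Shin and Strenner \cite{SS15} showed
that they are not. They call a number \emph{coronal} if it has a Galois
conjugate of modulus one. They proved that the stretch factor of a Penner root
is never coronal, while coronal stretch factors occur whenever $3g+n\ge5$. They
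left open whether there are further obstructions, and asked whether every
pseudo-Anosov class with non-coronal stretch factor is a Penner root
\cite[Question~1.1]{SS15}.

We show that there is no further obstruction on the stretch factor, that there
is one on the mapping class, and that Penner roots can be recognized.

\begin{mainthm}\leavevmode
\begin{enumerate}
\item A real number $\lambda$ is the stretch factor of a Penner root if and
only if it is a non-coronal bi-Perron unit. For such $\lambda$ and every
sufficiently large $r$, there is a pseudo-Anosov class $f$ on a closed surface,
with orientable foliations and stretch factor $\lambda$, such that $f^r$ is a
Penner product.
\item Every pseudo-Anosov class on a surface of negative Euler characteristic
has a lift to a finite unbranched cover that is not a Penner root.
\item There is an algorithm that, given a pseudo-Anosov class $f$ on $S_{g,n}$
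with $3g+n\ge5$, decides whether $f$ is a Penner root and, if so, writes a
power of $f$ as a Penner product.
\end{enumerate}
\end{mainthm}

Lifting preserves the stretch factor. So every non-coronal bi-Perron unit is
the stretch factor both of a Penner root and of a class that is not one. In
particular, the answer to the question of Shin and Strenner is negative.

The closest precedent for the first part concerns Thurston's construction.
Extending work of Pankau \cite{Pan}, Liechti and Pankau \cite{LP} proved that a
bi-Perron unit has a power that is a stretch factor from that construction
exactly when its conjugates are all real or unimodular. For Penner's
construction, Strenner \cite{Str} showed that the conjugates of the stretch
factors are dense in $\mathbb C$. In the first part above the whole minimal
polynomial is prescribed, and $\lambda$ itself is realized, not only a power.

The proof in \cite{SS15} rests on a quadratic form that increases along the
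orbits of Penner's matrices. For the first part we argue in the opposite
direction. A matrix with no eigenvalue on the unit circle has such a form, and
this makes a certain linear system solvable whose unknowns are intersection
numbers. The bi-Perron property gives a real solution with large positive
entries, which we round to an integral one. The use of lattice points in a cone
adapted to the leading eigenvector goes back to Lind \cite{Lin84}. Our mapping
classes are compositions of a multitwist and a rotation, as in \cite{Pen91}.
The idea of letting each curve meet those nearly opposite to it under the
rotation is taken from examples of Liechti and Strenner \cite{LS20}.

For the other two parts, we locate the twisting curves of a Penner product in
its flat structure. They are cores of short cylinders, which a finite cover can
destroy. Up to the action of $f$ there are finitely many such cylinders, and an
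area estimate then bounds the power of $f$ that has to be tested. This bound
depends on $f$, and we do not know whether it has to.

\begin{question}
Is there a number $k$, depending only on $S$, such that $f^k$ is a Penner
product for every Penner root $f\in\Mod(S)$?
\end{question}

\section{Proof of the Main Theorem}

Given $A$ and $B$, put $C=A\cup B$ and let $\Omega=(i(c,c'))_{c,c'\in C}$. Let
$Q_c$ be the linear map of $\R^C$ that adds $(\Omega v)_c$ to the
$c$-coordinate of $v$ and leaves the other coordinates alone. If
$\tau_{c_1}\cdots\tau_{c_l}$ is a Penner product, then $Q_{c_1}\cdots Q_{c_l}$
is primitive and its Perron--Frobenius eigenvalue is the stretch factor
\cite{Pen88}.

\subsection{Stretch factors of Penner roots}

Fix a non-coronal bi-Perron unit $\lambda$. Let $M\in\mathrm{GL}_d(\Z)$ be the
companion matrix of the least common multiple of the minimal polynomials of
$\lambda$ and $\lambda^{-1}$. There is an $M$-invariant decomposition
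\[
\R^d=\R u_+\oplus\R u_-\oplus W_+\oplus W_-,\qquad Mu_\pm=\lambda^{\pm1}u_\pm,
\]
where the eigenvalues on $W_+$ have modulus in $(1,\lambda)$ and those on $W_-$
have modulus in $(\lambda^{-1},1)$. Let $\pi_\pm$ be the projection onto
$\R u_\pm$, and put $W_0=\R u_+\oplus\R u_-$.

\para{The linear system}
For $r\ge3$, write $r=s+s'+1$ with $s'=s+\epsilon$ and $\epsilon\in\{0,1\}$,
and set
\[
R=M^s-M^{-s'-1},\qquad R'=M^{s'}-M^{-s-1}.
\]

\begin{prop}\label{prop:system}
There are integral matrices $P$ and $P'$ with $d$ columns such that the vectors
$Pu_+$ and $P'u_+$ are positive and, for all sufficiently large $r$, the system
\begin{equation}\label{eq:big}
EP'+FP'M^{-1}=PR,\qquad F^TP+E^TPM^{-1}=P'R'
\end{equation}
is solved by matrices $E$ and $F$ with positive integer entries.
\end{prop}

We reduce \eqref{eq:big} to a system for two $d\times d$ matrices $\xi,\eta$:
\begin{equation}\label{eq:small}
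\mathcal L(\xi,\eta):=(\xi+\eta M^{-1},\ \eta^T+\xi^TM^{-1})=(GR,\ G'R').
\end{equation}
If $G=P^TP$ and $G'=P'^TP'$ are invertible, substitution shows that a solution
of \eqref{eq:small} gives the solution
\begin{equation}\label{eq:lift}
E=PG^{-1}\xi\,G'^{-1}P'^T,\qquad F=PG^{-1}\eta\,G'^{-1}P'^T
\end{equation}
of \eqref{eq:big}. Solvability is governed by the operator
\[
\Delta(H)=H-M^{-T}HM^{-1}
\]
on $d\times d$ matrices, familiar from the Stein equation of stability theory.
If $\Delta(H)$ is positive definite, then $v^THv$ increases along the nonzero
orbits of $M$. Thus $H$ plays the role of the height function of \cite{SS15}.

\begin{lemma}\label{lem:solve}
Let $G$ and $G'$ be symmetric, with $G+G'=\Delta(H)$ for some $H$. Then
\eqref{eq:small} has a solution for every $r$. Suppose moreover that $H$ is
integral, and that $G=P^TP$ and $G'=P'^TP'$, where the rows of each of the
integral matrices $P$ and $P'$ generate $\Z^d$. Then \eqref{eq:big} has an
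integral solution for every $r$.
\end{lemma}

\begin{proof}
The second equation of \eqref{eq:small} says $\eta=R'^TG'-M^{-T}\xi$. The first
then becomes
\[
\Delta(\xi)=GR-R'^TG'M^{-1}.
\]
Modulo the image of $\Delta$ we have $(M^T)^jZ\equiv ZM^{-j}$ for all $Z$ and
all $j\in\Z$. Hence
\[
R'^TG'M^{-1}\equiv G'M^{-1}(M^{-s'}-M^{s+1})=-G'R.
\]
So $GR-R'^TG'M^{-1}\equiv(G+G')R=\Delta(HR)$, and a solution exists. The same
computation is valid over $\Z$, so under the additional hypotheses we may take
$\xi$ and $\eta$ integral.

In that case choose integral matrices $K,K'$ with $KP=K'P'=I$, and put
\[
E=K^T\xi K',\qquad V=(PR-EP')M,\qquad V'=P'R'-E^TPM^{-1}.
\]
By \eqref{eq:small} we have $P^TV=\eta=V'^TP'$. Therefore
$F=VK'+K^TV'^T-K^T\eta K'$ satisfies $FP'=V$ and $F^TP=V'$, which is
\eqref{eq:big}.
\end{proof}

\para{The rows of $P$ and $P'$}
These will be taken from the nonempty open cones of row vectors
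\[
U=\{p: 0<pu_-<pu_+<\sqrt\lambda\,pu_-\},\qquad
U'=\{p': 0<p'u_+<-p'u_-<\sqrt\lambda\,p'u_+\}.
\]
The next lemma is where we use that $\lambda$ is not coronal.

\begin{lemma}\label{lem:gram}
There are finite generating sets $\{p_i\}\subset U$ and $\{p'_j\}\subset U'$ of
$\Z^d$, and real numbers $\mu_i,\mu'_j>0$, such that the forms
$G_0=\sum\mu_i\,p_i^Tp_i$ and $G_0'=\sum\mu'_j\,p_j'^Tp'_j$ have the following
properties.
\begin{enumerate}
\item[(a)] The spaces $W_0,W_+,W_-$ are mutually orthogonal for both forms.
\item[(b)] $u_+^TG_0u_-=1$ and $u_+^TG_0'u_-=-1$.
\item[(c)] $G_0+G_0'$ lies in the image of $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the convex cone generated by the matrices $p^Tp$ with
$p\in U\cap\Z^d$. Its closure contains $p^Tp$ for all $p$ in the open set $U$.
So $\mathcal K$ spans the symmetric matrices, and it has the same nonempty
interior as its closure. The maps that are the identity on $W_0$ and $\pm1$ on
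each of $W_+$ and $W_-$ form a finite group. This group preserves $U$, hence
also the interior of $\mathcal K$. Averaging gives an interior point $G_0$
satisfying (a). Since $(pu_+)(pu_-)>0$ on $U$, we can rescale $G_0$ to get (b).

The cone $U$ contains a generating set of $\Z^d$, for instance a lattice point
far from its boundary together with its translates by the standard basis
vectors. Subtracting from $G_0$ a small multiple of $\sum p^Tp$, taken over this
set, leaves a point of $\mathcal K$. This gives the required expression for
$G_0$. The form $G_0'$ is obtained from $U'$ in the same way.

By (a) and (b), the spaces $\R u_+\oplus W_+$ and $\R u_-\oplus W_-$ are
orthogonal for $G_0+G_0'$. On each of them, no product of two eigenvalues of $M$
has modulus one, so $\Delta$ is invertible on the bilinear forms of that space.
This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
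We first solve the limiting system. For fixed $\epsilon$, as $s\to\infty$,
\[
\lambda^{-s}R\to R_\infty=\pi_+-\lambda^{\epsilon+1}\pi_-,\qquad
\lambda^{-s}R'\to R'_\infty=\lambda^\epsilon\pi_+-\lambda\pi_-.
\]
Define matrices $\alpha$ and $\beta$ by
\[
\alpha+\lambda^{-1}\beta=-u_+u_-^T,\qquad
\beta+\lambda^{-1}\alpha=\lambda^\epsilon u_-u_+^T.
\]
We claim that
\begin{equation}\label{eq:limit}
\alpha G_0'+\beta G_0'M^{-1}=R_\infty,\qquad
\beta^TG_0+\alpha^TG_0M^{-1}=R'_\infty.
\end{equation}
Indeed, all terms vanish on $W_\pm$ by Lemma \ref{lem:gram}(a). By (b), the
first left-hand side sends $u_+$ to $-u_+u_-^TG_0'u_+=u_+$, and $u_-$ to
$\lambda^{\epsilon+1}u_-u_+^TG_0'u_-=-\lambda^{\epsilon+1}u_-$. The second sends
$u_+$ to $\lambda^\epsilon u_+u_-^TG_0u_+=\lambda^\epsilon u_+$, and $u_-$ to
$-\lambda u_-u_+^TG_0u_-=-\lambda u_-$.

For $p\in U$ and $p'\in U'$, the numbers $z=-(pu_+)(p'u_-)$ and
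$z'=\lambda^\epsilon(pu_-)(p'u_+)$ are positive and satisfy
$\lambda^{-1}<z/z'<\lambda$. Hence
\begin{equation}\label{eq:positive}
p\alpha p'^T=\frac{z-\lambda^{-1}z'}{1-\lambda^{-2}}>0,\qquad
p\beta p'^T=\frac{z'-\lambda^{-1}z}{1-\lambda^{-2}}>0.
\end{equation}

Next we perturb the weights. Put $G=\sum m_i\,p_i^Tp_i$ and
$G'=\sum m'_j\,p_j'^Tp'_j$. The vectors $(m,m')$ for which $G+G'$ lies in the
image of $\Delta$ form a linear space defined over $\Q$. It contains
$(\mu,\mu')$, so it has rational points arbitrarily close to $(\mu,\mu')$. For
such a point, $\lambda^{-s}(GR,G'R')$ lies in the image of $\mathcal L$ by
Lemma \ref{lem:solve}. As $(m,m')\to(\mu,\mu')$ and $s\to\infty$, this pair
tends to
\[
(G_0R_\infty,\ G_0'R'_\infty)=\mathcal L(G_0\alpha G_0',\ G_0\beta G_0'),
\]
where the equality is \eqref{eq:limit}. The linear map $\mathcal L$ does not
depend on $r$ or on the weights, and it is open onto its image. So there are
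solutions of \eqref{eq:small} with
\[
\lambda^{-s}G^{-1}\xi\,G'^{-1}\to\alpha,\qquad
\lambda^{-s}G^{-1}\eta\,G'^{-1}\to\beta.
\]
By \eqref{eq:positive}, we can therefore fix a positive rational point $(m,m')$
and a constant $\sigma>0$ with the following property. For both values of
$\epsilon$ and all large $s$, some solution of \eqref{eq:small} satisfies
\[
p_iG^{-1}\xi\,G'^{-1}p_j'^T\ge\sigma\lambda^s,\qquad
p_iG^{-1}\eta\,G'^{-1}p_j'^T\ge\sigma\lambda^s\qquad\text{for all }i,j.
\]
Multiplying $(m,m')$ by a positive integer only changes $\sigma$. So we may
assume that the weights are integers and that $G+G'=\Delta(H)$ with $H$
integral. Let $P$ have the row $p_i$ repeated $m_i$ times, and let $P'$ have
the row $p'_j$ repeated $m'_j$ times. Then \eqref{eq:lift} is a real solution
of \eqref{eq:big} with all entries at least $\sigma\lambda^s$.

Finally we round. By Lemma \ref{lem:solve}, the system \eqref{eq:big} has an
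integral solution. The associated homogeneous system has integer coefficients
and does not depend on $r$, and its integral solutions form a cocompact lattice
in its real solutions. Thus every real solution of \eqref{eq:big} is within a
distance independent of $r$ of an integral one. For large $r$, an integral
solution this close to \eqref{eq:lift} is positive.
\end{proof}

\begin{cor}[First part of the Main Theorem]\label{cor:first}
The stretch factors of Penner roots are exactly the non-coronal bi-Perron
units. For each of them and all large $r$, there is a realization $f$ on a
closed surface, with orientable foliations, such that $f^r$ is a Penner
product.
\end{cor}

\begin{proof}
The conditions are necessary by the theorems of Fried and of Shin and Strenner
quoted in the introduction. Conversely, take $P,P',E,F$ from Proposition
\ref{prop:system}, and put $v=Pu_+$ and $v'=P'u_+$. Applying \eqref{eq:big} to
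$u_+$ gives
\begin{equation}\label{eq:eigen}
v=\lambda^{-r}v+\lambda^{-s}Ev'+\lambda^{-s-1}Fv',\qquad
v'=\lambda^{-r}v'+\lambda^{-s'}F^Tv+\lambda^{-s'-1}E^Tv.
\end{equation}

Let $\mathcal E$ be a finite set whose elements $e$ carry labels
$(i_e,j_e,s_e)$, with $E_{ij}$ elements labeled $(i,j,s)$ and $F_{ij}$ elements
labeled $(i,j,s+1)$. Choose permutations $\phi$ and $\psi$ of $\mathcal E$
whose cycles are the level sets of $i_e$ and of $j_e$, respectively. Take a
unit square for each $(e,t)\in\mathcal E\times\Z/r\Z$. Glue $(\phi(e),t)$ to
its right side and $(\psi(e),\,t-s_e+s_{\psi(e)})$ to its top side. The result
is a closed translation surface with an automorphism $\rho(e,t)=(e,t+1)$.

The squares $(e,t)$ with $i_e=i$ form a horizontal cylinder, with core
$a_{i,t}$. The squares $(e,t+s_e)$ with $j_e=j$ form a vertical cylinder, with
core $b_{j,t}$. All crossings have the same sign, so these curves are essential
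and in minimal position, and they cut the surface into disks. The nonzero
intersection numbers are
\[
i(a_{i,t},b_{j,t-s})=E_{ij},\qquad i(a_{i,t},b_{j,t-s-1})=F_{ij}.
\]
Equivalently, $b_{j,t}$ meets $a_{i,t-s'}$ in $F_{ij}$ points and
$a_{i,t-s'-1}$ in $E_{ij}$ points. Since $E$ and $F$ are positive, the surface
is connected. Its genus is at least two, because $a_{1,0}$ and $a_{1,1}$ are
disjoint and have different intersection numbers with the $b_{j,t}$.

Call the curves with second index $t$ the $t$th layer. They are pairwise
disjoint. Put
\[
\tau_t=\prod_iT_{a_{i,t}}\prod_jT_{b_{j,t}}^{-1},\qquad f=\rho^{-1}\tau_0.
\]
Then $f^r=\tau_{r-1}\cdots\tau_1\tau_0$ is a Penner product. Its foliations are
orientable because all crossings have the same sign.

For $-r\le t\le-1$, give $a_{i,t}$ the weight $\lambda^tv_i$ and $b_{j,t}$ the
weight $\lambda^tv'_j$. By \eqref{eq:eigen}, the maps $Q_c$ of layer
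$0\equiv-r$ multiply the weights of that layer by $\lambda^r$. The weights are
then given by the same formulas for $-r+1\le t\le0$, so the computation repeats
for layers $1,\dots,r-1$. Hence the matrix of $f^r$ has a positive eigenvector
with eigenvalue $\lambda^r$, and $f$ has stretch factor $\lambda$. (If some of
the curves are isotopic, regard them as one curve that is twisted several
times, and add their weights. This is compatible with the maps $Q_c$.)
\end{proof}

\subsection{Flat structures and finite covers}\label{sec:flat}

A pseudo-Anosov class $f$ has a flat structure $q$, with transition maps
$z\mapsto\pm z+\text{const}$, in which it is affine with derivative
$\pm\operatorname{diag}(\lambda^{-1},\lambda)$. This structure is unique up to
isotopy and rescaling of the two axes \cite{FLP}. Let $\Sigma$ be the set of
its cone points and punctures. For a closed geodesic $\gamma$ avoiding
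$\Sigma$, write $X(\gamma)$ and $Y(\gamma)$ for its horizontal and vertical
lengths, and put
\[
\theta(\gamma)=X(\gamma)Y(\gamma).
\]
This number is positive and invariant under $f$. The $f$-orbit of $\gamma$ has
exactly one member with $1\le Y/X<\lambda^2$, and $q$ has only finitely many
maximal cylinders of bounded circumference. So, up to homotopy, \emph{the
geodesics with $\theta$ below a given bound form finitely many $f$-orbits.}

\para{The structures $q(x,y)$}
Let $A$ and $B$ be as in Penner's construction. The cell decomposition dual to
$A\cup B$ has a quadrilateral around each crossing, and we place the punctures
at its vertices. Given positive vectors $x,y\in\R^C$, realize the quadrilateral
at a crossing of $a\in A$ and $b\in B$ as a parallelogram, respecting
orientation. The sides crossed by $a$ are the vectors $\pm(x_a,y_a)$, and the
sides crossed by $b$ are $\pm(x_b,-y_b)$. This defines a flat structure
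$q(x,y)$ of area
\[
x^T\Omega y=\sum_{a\in A}\bigl(x_a(\Omega y)_a+y_a(\Omega x)_a\bigr).
\]
Each corner contains exactly one axis direction. So the vertex in a $2h$-gon of
$S\setminus(A\cup B)$ has angle $h\pi$, and angle $\pi$ occurs only at
punctures.

The first assertion below is a flat version of Penner's computation with train
tracks. The move in its proof is related to the staircase moves of Delecroix
and Ulcigrai \cite{DU15}.

\begin{lemma}\label{lem:strip}
Up to isotopy, $q(Q_cx,y)=\tau_c\,q(x,Q_cy)$. Put $X=(\Omega x)_c$ and
$Y=(\Omega y)_c$. In this flat structure, $c$ is isotopic to a closed geodesic
with horizontal length $X$ and vertical length $Y$, and there is an immersed
open axis-parallel rectangle of area $XY/4$. Both avoid the vertices.
\end{lemma}

\begin{proof}
Suppose that $c\in A$. The case $c\in B$ is the mirror image. The
parallelograms crossed by $c$ form an annulus. In $q(Q_cx,y)$, its universal
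cover develops onto the region between $\Gamma$ and $\Gamma+(x_c+X,y_c)$. Here
$\Gamma$ is the graph of a strictly decreasing piecewise linear function
$\varphi$ with $\varphi(u+X)=\varphi(u)-Y$, and the deck translation is
$(X,-Y)$. Replace each cross edge $(x_c+X,y_c)$ by the edge $(x_c,y_c+Y)$ with
the same initial point. The new tiling has parameters $(x,Q_cy)$. The old and
new edges differ by the deck translation, so the new tiling is the image of the
old one under a Dehn twist about $c$. The twist has one sign for all $c\in A$
and the other sign for all $c\in B$. We fix the sign convention so that it is
$\tau_c$; for the other convention, exchange the two slopes in the definition
of $q(x,y)$.

The interior of the region contains
$\mathcal R=\{(u,u'):\varphi(u)<u'<\varphi(u)+Y\}$. The function
$\varphi(u)+Yu/X$ has period $X$, and its oscillation is less than $Y$ because
$\varphi$ decreases. So $\mathcal R$ contains a line of slope $-Y/X$, which
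projects to the required geodesic. The values of $\varphi(u+X/2)-\varphi(u)$ at
$0$ and $X/2$ add up to $-Y$, so this function equals $-Y/2$ at some $u_0$.
Then $\mathcal R$ contains the rectangle
$(u_0,u_0+X/2)\times(\varphi(u_0),\varphi(u_0)+Y/2)$.
\end{proof}

\para{The twisting sequence}
Suppose that $f^k=\tau_{c_1}\cdots\tau_{c_l}$ is a Penner product. Extend
$(c_j)$ periodically, and put
\[
w_j=\tau_{c_1}\cdots\tau_{c_j},\qquad\gamma_j=w_j(c_j)=w_{j-1}(c_j).
\]
Let $x^0$ and $y^0$ be Perron--Frobenius eigenvectors of
$Q_{c_1}\cdots Q_{c_l}$ and $Q_{c_l}\cdots Q_{c_1}$. Define $x^j$ and $y^j$ by
\[
x^{j-1}=Q_{c_j}x^j,\qquad y^j=Q_{c_j}y^{j-1}.
\]
These vectors are positive, since $x^l,x^{2l},\dots$ are positive multiples of
$x^0$. Lemma \ref{lem:strip} gives $q(x^0,y^0)=w_j\,q(x^j,y^j)$. In particular,
the area $(x^j)^T\Omega y^j$ is independent of $j$, so $x^l=\Lambda^{-1}x^0$
and $y^l=\Lambda y^0$ for the same $\Lambda>1$. Thus $f^k=w_l$ is affine in
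$q(x^0,y^0)$, with derivative $\pm\operatorname{diag}(\Lambda^{-1},\Lambda)$.
After rescaling $x^0$ and $y^0$, we have $q(x^0,y^0)=q$. By Lemma
\ref{lem:strip}, each $\gamma_j$ is represented by a closed geodesic of $q$
avoiding $\Sigma$, with
\begin{equation}\label{eq:XY}
X(\gamma_j)=(\Omega x^j)_{c_j},\qquad Y(\gamma_j)=(\Omega y^j)_{c_j},
\end{equation}
and $S\setminus\Sigma$ contains an immersed axis-parallel rectangle of area
$\theta(\gamma_j)/4$.

\begin{prop}[Second part of the Main Theorem]\label{prop:second}
If $\chi(S)<0$ and $f\in\Mod(S)$ is pseudo-Anosov, then some lift of $f$ to a
finite unbranched cover is not a Penner root.
\end{prop}

\begin{proof}
Since $\chi(S)<0$, the set $\Sigma$ is nonempty, and every point is within
bounded distance of it. So the shorter side of an axis-parallel rectangle
immersed in $S\setminus\Sigma$ is bounded. A power of $f$ makes the ratio of
the sides at most $\lambda^2$ without changing the area. Hence the areas of
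these rectangles are bounded by some $\kappa$.

Consider the conjugacy classes in $\pi_1(S)$ of the closed geodesics avoiding
$\Sigma$, primitive or not, with $\theta\le4\kappa$. They are nontrivial and
form finitely many $f$-orbits. As $\pi_1(S)$ is finitely generated and
residually finite, some characteristic subgroup of finite index misses a
representative of each orbit. It then misses all of these classes.

Lift $f$ and $q$ to the corresponding cover. Rectangles in the cover that avoid
the cone points and punctures project to $S\setminus\Sigma$, so they have area
at most $\kappa$. If the lift of $f$ were a Penner root, its twisting sequence
would give a closed geodesic in the cover that avoids the cone points and
punctures and has $\theta\le4\kappa$. Its projection to $S$ contradicts the
choice of the subgroup.
\end{proof}

\subsection{Recognizing Penner roots}

Now let $3g+n\ge5$, let $f$ be a pseudo-Anosov class given as a word in
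standard generators, and normalize $q$ to have area one. We call a quantity
\emph{computable} if an algorithm obtains it from $S$ and $f$ alone.

We use some standard algorithms. That of Bestvina and Handel \cite{BH95} yields
a Markov partition for $f$, and hence a polygonal description of $q$ with
coordinates in $\Q(\lambda)$. By unfolding polygons one lists the saddle
connections of bounded length, and with them the cylinders of bounded
circumference. One can also compute intersection numbers and images of curves,
test whether curves fill, and test equality in $\Mod(S)$.

\para{The candidate curves}
Let $\cZ$ be the set of isotopy classes of cores of flat cylinders of $q$ with
$\theta<1$. Let $\cZ_0$ consist of those with $1\le Y/X<\lambda^2$. These have
$X<1$ and $Y<\lambda$, so $\cZ_0$ is finite and computable. For $\gamma\in\cZ$,
let $t(\gamma)$ be the integer with $f^{-t(\gamma)}(\gamma)\in\cZ_0$. The
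function $\theta$ takes finitely many values on $\cZ$. If $\cZ$ is nonempty, we
can therefore compute its minimum $\theta_0$, and also the least positive
number $\delta$ of the form
\[
1-\theta(\zeta_1)-\dots-\theta(\zeta_h),\qquad h\ge0,\quad\zeta_i\in\cZ.
\]

Let $d_S$ be the distance in the curve graph. It satisfies
$d_S(a,b)\le2i(a,b)+1$ \cite[Lemma~2.1]{MM99}. Gadre and Tsai \cite{GT11} give
an explicit $\ell>0$, depending only on $S$, that bounds from below the
asymptotic translation length of every pseudo-Anosov class. By subadditivity,
$d_S(\gamma,f^j\gamma)\ge\ell|j|$. Hence
\begin{equation}\label{eq:proper}
d_S(\gamma,\gamma')\ge\ell\,|t(\gamma)-t(\gamma')|-D_0
\qquad\text{for }\gamma,\gamma'\in\cZ,
\end{equation}
where $D_0$ is a computable upper bound for the diameter of $\cZ_0$.

In the next three lemmas we assume that $f$ is a Penner root, and we use the
twisting sequence of Section \ref{sec:flat}. The set $C$ has at most
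$N=6g-6+2n$ elements.

\begin{lemma}\label{lem:mult}
Every $\gamma_j$ lies in $\cZ$, and no curve occurs more than $N/\theta_0$
times in the sequence $(\gamma_j)$.
\end{lemma}

\begin{proof}
Suppose that $(\gamma_i,c_i)=(\gamma,c)$ for $h\ge1$ indices $i$, the last of
which is $j$. By \eqref{eq:XY}, each of these steps adds $Y(\gamma)$ to $y_c$.
So $1\ge y^j_c\,(\Omega x^j)_c>h\,\theta(\gamma)$. Both claims follow.
\end{proof}

The main point is that $A$ and $B$ cannot be far apart.

\begin{lemma}\label{lem:gap}
We have $d_S(\gamma_j,\gamma_{j+1})\le8/\delta+3$ for all $j$.
\end{lemma}

\begin{proof}
The two curves are the images of $c_j$ and $c_{j+1}$ under $w_j$. So it is
enough to find $a\in A$ and $b\in B$ with $d_S(a,b)\le8/\delta+1$. As
$\delta\le1$, we may assume that every pair $a\in A$, $b\in B$ fills $S$. We
show that $\omega=\min_{a,b}\Omega_{ab}$ is then at most $4/\delta$.

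First we claim that
\begin{equation}\label{eq:cross}
\Omega_{ab}\le2\,\Omega_{ab_0}\Omega_{a_0b}
\qquad\text{for all }a,a_0\in A\text{ and }b,b_0\in B.
\end{equation}
This is clear if $a=a_0$ or $b=b_0$. Otherwise $b_0$ cuts $a$ into
$\Omega_{ab_0}$ arcs, and $a_0$ cuts $b$ into $\Omega_{a_0b}$ arcs. Each arc
lies in a disk or once-punctured disk complementary to $a_0\cup b_0$. An arc of
$a$ cuts off an unpunctured disk from its region. Since there are no bigons,
every component of the intersection of this disk with an arc of $b$ contains an
endpoint of that arc. So two such arcs cross at most twice, and
\eqref{eq:cross} follows.

Consider a maximal run $c_{j+1},\dots,c_{j'}$ of curves of $A$, with $j\ge l$.
For $a\in A$, the numbers $X_a=(\Omega x^i)_a$ and $Y_a=(\Omega y^i)_a$ are
independent of $i\in[j,j']$. Each twist about $a$ in the run decreases $x_a$ by
$X_a$. Computing the area at time $j$, we get
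\begin{equation}\label{eq:area}
\sum_{a\in A}x_a^{j'}Y_a+\sum_{a\in A}y_a^jX_a
=1-\sum_{i=j+1}^{j'}\theta(\gamma_i)\ \ge\ \delta,
\end{equation}
where the inequality holds because the left-hand side is positive.

Let $a_0=c_{j'}\in A$ and $b_0=c_{j'+1}\in B$. Then $y^{j'}_{a_0}\ge Y_{a_0}$,
and so $y^{j'+1}_{b_0}\ge\omega Y_{a_0}$. By \eqref{eq:cross}, every $a\in A$
satisfies
\[
(\Omega y^{j'+1})_a\ \ge\ \Omega_{ab_0}\,\omega\,Y_{a_0}
=\omega\sum_{b\in B}\Omega_{ab_0}\Omega_{a_0b}\,y_b^{j'}
\ \ge\ \frac\omega2\,Y_a.
\]
Since $x_a^{j'+1}=x_a^{j'}$ and the area at time $j'+1$ is one, the first sum
in \eqref{eq:area} is at most $2/\omega$. In the same way, the choice
$a_0=c_{j+1}$ and $b_0=c_j$ gives $(\Omega x^{j-1})_a\ge\omega X_a/2$. Since
$y_a^{j-1}=y_a^j$, the second sum is at most $2/\omega$ as well. Therefore
$\delta\le4/\omega$.
\end{proof}

By \eqref{eq:proper} and Lemma \ref{lem:gap}, there is a computable integer $J$
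with $|t(\gamma_{j+1})-t(\gamma_j)|\le J$ for all $j$.

\begin{lemma}\label{lem:close}
There is a computable number $l_0$ with the following property. For some
$0\le j<j'\le l_0$, the curves $c_{j+1},\dots,c_{j'}$ fill $S$, and
$w_{j'}w_j^{-1}=f^e$ with $0<|e|\le Jl_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:proper} and Lemma \ref{lem:mult}, there is a computable $L$ such
that any $L$ consecutive terms of $(\gamma_j)$ include two at distance at least
three. It follows that $c_{j+1},\dots,c_{j+L}$ fill $S$ for every $j$. Indeed,
a curve $\zeta$ disjoint from all of them would be fixed by their twists, and
then $w_j(\zeta)$ would be disjoint from $\gamma_{j+1},\dots,\gamma_{j+L}$.

Define the \emph{type} of $j$ to be the tuple $(c_{j+1},\dots,c_{j+L})$ together
with the $f$-orbit of the tuple $(\gamma_{j+1},\dots,\gamma_{j+L})$. There are
at most $\nu=(N|\cZ_0|(2J+1))^L$ types. Suppose that $j_0$ and $j$ have the
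same type, with $\gamma_{j+i}=f^{e(j)}(\gamma_{j_0+i})$ for $1\le i\le L$. Then
$h_j=w_{j_0}^{-1}f^{-e(j)}w_j$ fixes each of the curves
\[
\tau_{c_{j_0+1}}\cdots\tau_{c_{j_0+i-1}}(c_{j_0+i}),\qquad1\le i\le L.
\]
A class that fixes a curve commutes with its twist, so by induction $h_j$ fixes
$c_{j_0+1},\dots,c_{j_0+L}$. The classes fixing these filling curves form a
finite group. By Nielsen realization \cite{Ker83} and the Hurwitz bound, its
order is at most $42|\chi(S)|$.

Put $l_0=42|\chi(S)|\nu L$. Among the multiples of $L$ in $[0,l_0]$, more than
$42|\chi(S)|$ have the same type. Two of them, say $j<j'$, satisfy
$h_j=h_{j'}$. So $w_{j'}=f^ew_j$ with $e=e(j')-e(j)$. Since $j'-j\ge L$, the
curves $c_{j+1},\dots,c_{j'}$ fill. Thus $f^e$ is conjugate to the Penner
product $\tau_{c_{j+1}}\cdots\tau_{c_{j'}}$, and $e\ne0$. Finally,
$\gamma_{j'+1}=f^e(\gamma_{j+1})$ gives $|e|\le J(j'-j)$.
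\end{proof}

\begin{prop}[Third part of the Main Theorem]\label{prop:third}
There is an algorithm that decides whether $f$ is a Penner root and, if so,
writes a power of $f$ as a Penner product.
\end{prop}

\begin{proof}
If $\cZ_0$ is empty, the answer is no by Lemma \ref{lem:mult}. Otherwise
compute $J$ and $l_0$. List the finitely many sequences
$\zeta_1,\dots,\zeta_h$ in $\cZ$ with $h\le l_0$ and $|t(\zeta_i)|\le Jl_0$,
together with all choices of signs $\epsilon_i=\pm1$. For each, define curves
$z_i$ recursively by
\[
z_i=\bigl(T_{z_1}^{\epsilon_1}\cdots T_{z_{i-1}}^{\epsilon_{i-1}}\bigr)^{-1}(\zeta_i).
\]
Test whether curves $z_i$ with the same sign have intersection number zero,
whether the $z_i$ fill $S$, and whether
$T_{z_1}^{\epsilon_1}\cdots T_{z_h}^{\epsilon_h}=f^e$ for some
$0<|e|\le Jl_0$.

If a sequence passes all three tests, it exhibits $f^e$ as a Penner product.
Then $f^{|e|}$ is one too, since inverting a Penner product exchanges the roles
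of $A$ and $B$. Conversely, suppose that $f$ is a Penner root. Take $j$ and
$j'$ from Lemma \ref{lem:close}, and put $t=t(\gamma_{j+1})$. The sequence
$\zeta_i=f^{-t}(\gamma_{j+i})$, $1\le i\le j'-j$, with the signs of the
$\tau_{c_{j+i}}$, is on the list. It has $z_i=f^{-t}w_j(c_{j+i})$, so it passes
the tests.
\end{proof}

Corollary \ref{cor:first} and Propositions \ref{prop:second} and
\ref{prop:third} together prove the Main Theorem.

\section{Remarks on the stretch factors of Penner roots}

\para{Examples}
Let $\lambda$ be a Pisot unit of degree at least three. Its other conjugates
have modulus less than one, and the product of their moduli is $\lambda^{-1}$.
So $\lambda$ is a non-coronal bi-Perron unit, and hence the stretch factor of a
Penner root. If $\lambda$ has a nonreal conjugate, then by \cite{LP} no power
of it comes from Thurston's construction unless some power of it is totally
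real. The real root of $x^3-x-1$ is the smallest example.

\para{The exponent and the genus}
The lower bound on $r$ in the first part must depend on $\lambda$. Penner
products have stretch factor at least $\sqrt5$ \cite[Appendix~B]{Lei04},
whereas the Penner roots in \cite{Pen91} have stretch factors tending to one.
The surface must depend on $\lambda$ as well, since the degree of a stretch
factor is bounded in terms of the surface. We have not estimated the genus in
the first part or the degree of the cover in the second, and we do not
determine which numbers occur on a given surface.

\end{document}
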